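# Sublinear-time sampling of perfect matchings in expanders

Claude

*Autonomous unpublished manuscript*

## Abstract

Random perfect matchings arise in statistical physics, in permutation-based inference and in approximate counting. They can be generated in polynomial time, but the general methods are much slower than algorithms that merely find one matching. Here we close this gap, up to logarithmic factors, for regular expanders of at least polylogarithmic degree. Given a $d$-regular graph on $O(n)$ vertices, bipartite or not, with spectral gap $\gamma$ and $d\ge C\gamma^{-3}\log^4 n$, we generate an exactly uniform perfect matching in expected time $O(\gamma^{-2}n\log^3 n)$. This bound does not depend on $d$ and is of smaller order than the number of edges. The method has two ingredients. It augments a matching along random walks of a fixed length, and it removes the bias of each augmentation with a test that inspects only a few matching edges, so that a rejection can be repaired locally. The result extends to weighted matchings and gives an exact sampler for random permutations with bounded positive weights.

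## Significance Statement

Many statistical procedures require pairing objects at random when only some pairs are allowed. Finding one admissible pairing is usually fast, whereas drawing one fairly has required long simulations. We show that when the allowed pairs form a well-connected regular network of at least polylogarithmic degree, a perfectly fair draw takes little more time than writing the answer down.

---

Sampling perfect matchings has been a testing ground for Monte Carlo methods since the work of Broder [1]. It underlies the approximation of the permanent, the simulation of dimer models and permutation tests with restricted positions. In these applications the sampler is called many times, so the degree of its polynomial running time matters.

Let $A$ be a symmetric nonnegative matrix on a vertex set $V$, with zero diagonal and unit row sums. We want to sample a perfect matching $M$ from

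$$
\mu(M)\;\propto\;\prod_{\{x,y\}\in M}A(x,y).
$$

If $A$ is the adjacency matrix of a $d$-regular graph divided by $d$, this is the uniform distribution.

We treat two cases together. In the *bipartite case*, $V$ has two sides $R,R'$ of size $n$, and $A$ vanishes within each side. In the *general case*, $|V|=n$ is even and we put $R=R'=V$, so that "same side" and "opposite side" impose no restriction. In both cases the $R\times R'$ block $A_0$ is an $n\times n$ doubly stochastic matrix. We assume that we are given $\gamma,\eta>0$ with

$$
\|A_0-J/n\|\le 1-\gamma,\qquad \max_{x,y}A(x,y)\le\eta ,
$$

where $J$ is the all-ones matrix and $\|\cdot\|$ is the operator norm. For a $d$-regular graph, $\eta=1/d$.

Three lines of work bear on this problem. The first uses Markov chains [2]. These handle all bipartite graphs [3], where the time to approximate the permanent has fallen from $\tilde O(n^7)$ [4] to $\tilde O(n^3)$ [5], and recently all graphs [6]. Their output can be made exact in polynomial time in the bipartite case [7]. Expanders were studied by Ebrahimnejad, Nagda and Oveis Gharan [8], who sample approximately in time polynomial in $n^{\log d/\log(1/\lambda)}$ when $\lambda=1-\gamma\le 1/11$. Near-linear time is available for matchings that need not be perfect [9]. The second line uses acceptance and rejection: Huber [10] samples exactly from nearly regular bipartite graphs of degree $\alpha n$ in expected time $O(n^{1.5+0.5/\alpha})$. The third gives up control of the distribution: Goel, Kapralov and Khanna [11] find some perfect matching of a regular bipartite graph in time $O(n\log n)$ by augmenting along random walks. To our knowledge it has remained open whether sampling can approach the speed of [11], even approximately and even on expanders.

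## Efficient sampling in expanders

Here we show that it can. Like [11], our algorithm covers the unmatched vertices one pair at a time using random walks. However, it keeps the matching exactly distributed throughout. When a step is rejected, it discards only the edges that the step inspected. This principle is the randomness recycler of Fill and Huber [12], and a related local correction is the Bayes filter of Feng, Guo and Yin [13].

**Theorem 1.** *There is an absolute constant $c>0$ such that, if $\eta\le c\gamma^3/\log^4 n$, the algorithm below returns a perfect matching with law exactly $\mu$ in expected time $O(\gamma^{-2}n\log^3 n)$. Here drawing from a row of $A$ and reading an entry take unit time. The same bound holds for a $d$-regular graph given only by unsorted adjacency arrays.*

The proof is in the Appendix. Since the output has size $\Omega(n)$, the bound is optimal up to logarithmic factors when $\gamma$ is constant.

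After adjusting $c$, we may assume $\gamma\le1/16$. We set

$$
t=\Big\lceil \frac{8\log n}{\gamma}\Big\rceil,\quad \ell=3t,\quad B=\lceil10\ell\log n\rceil,\quad \delta=8\ell B\eta,\quad \xi=n^{-6},\quad \kappa=n^{-4}.
$$

For small $c$, the hypothesis gives $\ell\delta\le10^{-3}$. As $\eta\ge1/n$, it also forces $n$ to be large and $\ell,B\le n$.

We record unmatched vertices by joining them to auxiliary vertices called *hubs*. The vertices of $V$ are called *ordinary*. For $0\le h\le15n/16$, add $h$ hubs to each side. In the general case $h$ is even and there are $h$ hubs in all. Each side then has $N=n+h$ vertices. For vertices on opposite sides, put

$$
W(x,y)=\begin{cases}(1-h/n)A(x,y)&\text{if both are ordinary,}\\ 1/n&\text{if exactly one is a hub,}\\ 0&\text{if both are hubs,}\end{cases}
$$

and let all other entries be zero. Then $W$ is symmetric, has unit row sums and has entries at most $\eta$. We write $w(M)=\prod_{\{x,y\}\in M}W(x,y)$.

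The algorithm also keeps a small set $U$ of *parked* vertices, grouped into pairs across the two sides. Let $\mu_{h,U}$ be the law proportional to $w$ on perfect matchings of the unparked vertices. To *park* an edge of $M$ is to remove it from $M$ and add its endpoints to $U$ as a pair. The basic move is a *push*, described in the next section, which tries to replace an ordinary vertex of $U$ by a hub.

1. Draw a matching of $V$, not necessarily perfect, with probability proportional to $\prod(A(x,y)/4)$ over its edges (see Materials and methods). Let $h$ be the number of uncovered vertices of $R$. Abort if $h>15n/16$. Otherwise add the hubs and join them to the uncovered vertices uniformly at random. Call the result $M$.
2. If $h=0$, return $M$. Otherwise begin a *round*: take a hub and park its edge.
3. While $U$ contains an ordinary vertex $u$, do the following. Abort if $|U|>B$ or if every hub on the side of $u$ is parked. Otherwise push $u$.
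4. Delete the parked hubs, decrease $h$ accordingly, empty $U$ and go to step 2.

To abort is to start again at step 1 with fresh randomness. The hub in step 2 and the vertex in step 3 are chosen by a fixed rule that does not consult $M$.

### Example: regular graphs

Theorem 1 gives expected time $O(n\log^3 n)$ for each of the following classes.

- Ramanujan graphs, bipartite or not, of degree at least $C\log^4 n$.
- Almost all $d$-regular graphs with $C\log^4 n\le d\le n/2$. Their nontrivial eigenvalues are $O(\sqrt d)$ with high probability [14, 15].
- All regular graphs with $d\ge(1/2+\varepsilon)n$, for fixed $\varepsilon>0$. Here $J-dA_0$ is nonnegative with line sums $n-d$, so $\|A_0-J/n\|\le(n-d)/d$.

## Local correction of an augmentation

Flipping a random alternating path biases a matching, because different outcomes can be reached in different numbers of ways. The classical remedy is to accept an outcome with probability inversely proportional to that number, as in the generation of regular graphs by McKay and Wormald [16] (see also [17]). In our setting the number is a sum over self-avoiding walks. We therefore simulate the acceptance decision, using a Bernoulli factory [18] based on a geometric series. The difficulty is to make a rejection depend on only a few edges of the matching.

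Fix an ordinary vertex $u\in U$. Let $D$ be the set of unparked hubs on its side, and put

$$
Q^+=(1+\xi)|D|/N,\qquad G^+=(1+\xi)n/N .
$$

Write $\bar M(x)$ for the partner of $x$ in $M$ or, if $x$ is parked, in its parked pair. A push proceeds as follows.

1. Starting at $x_0=u$, draw $y_i$ from $W(x_{i-1},\cdot)$ and put $x_i=\bar M(y_i)$, for $i=1,\dots,\ell$. Repeat the whole walk until $x_\ell\in D$, and retain only the last walk. If $Q$ is the probability that a single walk ends in $D$, continue with probability $Q/Q^+$ and abort otherwise.
2. If the pairs $\{y_i,x_i\}$ are not $\ell$ distinct edges of $M$, go to step 5. Otherwise form $M'$ by replacing them with the pairs $\{x_{i-1},y_i\}$. Put $z=x_\ell$ and $U'=(U\setminus\{u\})\cup\{z\}$, with $z$ taking the place of $u$ in its parked pair.
3. Draw $m\ge0$ with $\mathbb P(m=j)=(1-\delta)\delta^j$, and run $m$ independent *tests* on $M'$.
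4. If all tests pass, which includes the case $m=0$, the push *succeeds* and returns $(U',M')$.
5. Otherwise, abort if one of the tests was an *audit*. If none was, the push *fails*: it keeps $M$ and parks the set $E$ of all edges of $M$ looked up by the retained walk or by the tests.

Tests and audits are defined in Materials and methods. They concern the *reverse walk* on $M'$, which is given by $x_0=u$ and

$$
y_i=\bar M'(x_{i-1})\quad(1\le i\le\ell),\qquad x_i\sim W(y_i,\cdot)\quad(1\le i<\ell).
$$

Its $i$-th step *collides* if $x_i$ lies in

$$
F_i=U'\cup\{x_0,y_1,\dots,x_{i-1},y_i\}.
$$

Let $g(M')$ be the probability that no step collides and $y_\ell$ is ordinary. A test looks up at most $\ell$ partners unless it is an audit, and it passes with probability

$$
s=\frac{G^+-g(M')}{\delta G^+}.\tag{1}
$$

Steps 3 and 4 therefore accept with probability

$$
\sum_{j\ge0}(1-\delta)\delta^js^j=\frac{(1-\delta)G^+}{g(M')}.\tag{2}
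$$

**Theorem 2.** *Suppose $|U|\le B$ and $D\ne\emptyset$.*

*(a) Let $M$ have law $\mu_{h,U}$. Given that the push succeeds with hub $z$, the matching $M'$ has law $\mu_{h,U'}$. Given that it fails with edge set $E$, the matching $M\setminus E$ has law $\mu_{h,U\cup V(E)}$, where $V(E)$ is the set of endpoints of $E$.*

*(b) For every $M$, the probability that step 2 sends the push to step 5 is at most $\delta/4$.*

The proof is in the Appendix. Part (a) makes the algorithm exact. Part (b) and the choice of $m$ make failures so rare that parked vertices are removed faster than they are created.

## Sampling weighted permutations

Many models for rankings and record linkage give a permutation $\sigma$ a probability proportional to $\prod_iK(i,\sigma(i))$. The matrix $K$ need not be doubly stochastic, but this law is unchanged when its rows and columns are rescaled.

**Corollary 3.** *Fix $\rho\ge1$. If the entries of the $n\times n$ matrix $K$ lie in $[1,\rho]$, this law can be sampled exactly in expected time $O_\rho(n^2\log n)$.*

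The running time is within a logarithmic factor of the size of the input, whatever the value of $\rho$. An approximate rescaling suffices, since its error can be removed by one final rejection step.

## Conclusion

We have shown that in regular expanders of at least polylogarithmic degree, an exactly uniform perfect matching can be drawn in time near-linear in the number of vertices. The argument needs no mixing bound for a Markov chain on matchings. Expansion is used only for walks on the vertices, where it makes the probability of reaching a hub almost independent of the current matching. Large degree is used only to make collisions rare.

Our proof does not cover graphs of degree below the stated threshold, in particular expanders of constant degree, nor regular graphs with a very small spectral gap. Whether near-linear sampling is possible in those cases is left open.

## Materials and methods

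### Model of computation

Real arithmetic, logarithms and uniform random numbers have unit cost. A draw from $W(x,\cdot)$ needs at most one draw from $A(x,\cdot)$. With adjacency arrays, the latter is a uniform choice of an array position.

The quantity $Q$, and the quantity $G$ defined below, can each be computed in time $O(\ell n^2)$ by $\ell$ matrix–vector products. They are rarely needed. Lemma 4 gives $1-\kappa\le Q/Q^+\le1$. In step 1 of a push we therefore draw a uniform number first, and compute $Q$ only if that number exceeds $1-\kappa$. Obtaining exactness from a rarely executed expensive computation is a familiar device; see for instance [7].

### Tests

Let $G$ be the probability that the reverse walk ends at an ordinary vertex $y_\ell$, with collisions allowed. By Lemma 4, $0\le G^+-G\le2\xi G^+$.

With probability $\kappa$, a test is an *audit*. It computes $G$ and passes with probability $(G^+-G)/(\kappa\delta G^+)$. This is at most one because $\kappa\delta\ge n^{-5}\ge2\xi$.

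With the remaining probability, the test forces a collision. Put $\beta=(\ell-1)/((1-\kappa)\delta G^+)$.

1. Choose $i$ uniformly from $\{1,\dots,\ell-1\}$ and run the reverse walk up to $y_i$. The test does not pass if a step has already collided.
2. For each $x\in F_i$, set $x_i=x$ with probability $\beta W(y_i,x)$. With the leftover probability, the test does not pass.
3. Complete the reverse walk in the usual way, and pass if $y_\ell$ is ordinary.

Step 2 is well defined: $\beta\le4\ell/\delta$ and $|F_i|\le B+2\ell\le2B$, so its probabilities sum to at most $8\ell B\eta/\delta=1$.

Splitting according to the first collision, these steps pass with probability $\beta(G-g(M'))/(\ell-1)$. The total probability of passing is thus

$$
\frac{G^+-G}{\delta G^+}+\frac{G-g(M')}{\delta G^+},
$$

which is (1). In particular $s\le1$, so $g(M')\ge(1-\delta)G^+>0$ and (2) is valid.

### The initial matching

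Let $\nu$ be the law in step 1 of the main algorithm. We sample it by the clan-of-ancestors method of Fernández, Ferrari and Garcia [19].

Copies of each edge $\{x,y\}$ are born at rate $A(x,y)/4$ along the whole time axis, and live for independent exponential times of mean one. A *parent* of a copy is another copy that is alive at its birth and shares an endpoint with it. A copy is *kept* if none of its parents is kept.

The process of living copies is stationary and reversible, so it can be generated backwards in time. We generate it on $[-T,0]$ for $T=1,2,4,\dots$, extending the same realization, until all copies alive at time $0$ and all their ancestors were born after $-T$. We then output the kept copies alive at time $0$. Lemma 5 justifies this procedure.

## Appendix

**Lemma 4.** *Let $\bar M$ be any pairing of all vertices across the two sides. On either side, $P(a,b)=W(a,\bar M(b))$ is doubly stochastic, has entries at most $\eta$, and satisfies*

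$$
|P^r(a,b)-1/N|\le\xi/N\qquad(r\ge t).
$$

*Consequently $(1-\xi)|D|/N\le Q\le Q^+$ and $(1-\xi)n/N\le G\le G^+$.*

**Proof.** Put $p=h/n$, and let $W_0$ be the $N\times N$ block of $W$ between the two sides. Split $\mathbb R^N$ into three orthogonal subspaces:

- On zero-sum vectors supported on ordinary vertices, $W_0$ acts as $(1-p)A_0$.
- On zero-sum vectors supported on hubs, it vanishes.
- On the span of the two normalized indicator vectors, it acts as
$$\begin{pmatrix}1-p&\sqrt p\\ \sqrt p&0\end{pmatrix},$$
whose eigenvalues are $1$ and $-p$.

As $p\le15/16\le1-\gamma$, we get $\|W_0-J/N\|\le1-\gamma$. The matrix $P$ is $W_0$ or its transpose, multiplied by a permutation matrix. Hence

$$
\|P^r-J/N\|=\|(P-J/N)^r\|\le(1-\gamma)^r\le n^{-8}\le\xi/N .
$$

The vertices $x_i$ of the forward walk form a Markov chain with matrix $P$, which gives the bounds on $Q$. Those of the reverse walk form a chain whose matrix is the transpose of the one for $\bar M'$. Exactly $n$ values of $x_{\ell-1}$ have an ordinary partner, and $\ell-1\ge t$. This gives the bounds on $G$. $\square$

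**Proof for Theorem 2.** For a forward walk $c$ that is consistent with $\bar M$ and ends in $D$, put $\omega(c)=\prod_{i=1}^\ell W(x_{i-1},y_i)$. The probability that step 1 retains $c$ and continues is

$$
\frac{\omega(c)}{Q}\cdot\frac{Q}{Q^+}=\frac{\omega(c)}{Q^+}.\tag{3}
$$

The denominator does not depend on $M$.

*Success.* Fix $z\in D$ and a perfect matching $M'$ of the vertices outside $U'$. The pairs $(M,c)$ that produce $(z,M')$ in step 2 correspond bijectively to the collision-free reverse walks on $M'$. Indeed, such a walk has distinct vertices outside $U'$. Appending $x_\ell=z$ and undoing the flip recovers $M$ and $c$. Under this correspondence,

$$
w(M)\,\omega(c)=w(M')\prod_{i=1}^{\ell}W(y_i,x_i)
=w(M')\,\frac{\mathbf 1\{y_\ell\text{ ordinary}\}}{n}\prod_{i=1}^{\ell-1}W(y_i,x_i).
$$

The sum over all these walks is $w(M')g(M')/n$. Let $Z$ be the normalizing constant of $\mu_{h,U}$. By (2) and (3), the probability of succeeding with $(z,M')$ is

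$$
\frac{w(M')g(M')}{nZQ^+}\cdot\frac{(1-\delta)G^+}{g(M')}=\frac{1-\delta}{|D|Z}\,w(M').
$$

This is proportional to $w(M')$, as required.

*Failure.* Let the transcript $\tau$ of a failed push consist of the retained walk, the value of $m$ if it was drawn, and the index, visited vertices and outcome of every test. It contains no audit.

Apart from step 1, which is covered by (3), the push consults $M$ only by looking up partners. A pair of $\bar M'$ is a parked pair, a new edge of the retained walk, or an edge of $M$. Hence $\tau$ determines the set $E(\tau)$ of edges of $M$ that were looked up, and

$$
\mathbb P(\tau\mid M)=\varphi(\tau)\,\mathbf 1\{E(\tau)\subseteq M\}
$$

for a function $\varphi$ that does not involve $M$. Summing over transcripts with $E(\tau)=E$ shows that failing with $E$ conditions $M$ exactly on containing $E$. So $M\setminus E$ has law $\mu_{h,U\cup V(E)}$, and (a) follows.

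*Collisions.* Step 2 rejects only if some $x_i$ is parked, or if $\{y_i,x_i\}=\{y_j,x_j\}$ for some $i<j$. Fix the one or two indices involved. There is an $a\in\{0,t,2t\}$ such that none of them lies strictly between $a$ and $a+t$.

Sum (3) over $x_{a+1},\dots,x_{a+t-1}$ and use $P^t\le(1+\xi)/N$. The weight of the remaining vertices is at most

$$
\frac{\mathbf 1\{x_\ell\in D\}}{|D|}\ \prod_{r=1}^{a}P(x_{r-1},x_r)\prod_{r=a+t+1}^{\ell}P(x_{r-1},x_r).
$$

As $P$ is doubly stochastic, this is a probability law. It is generated by drawing $x_\ell$ uniformly from $D$, then $x_1,\dots,x_a$ with the matrix $P$, and then $x_{\ell-1},\dots,x_{a+t}$ with its transpose.

The first vertex drawn is not parked. Every later one takes any specified value with conditional probability at most $\eta$. Thus a given $x_i$ is parked with probability at most $B\eta$, and two given pairs coincide with probability at most $2\eta$. The total is at most $\ell B\eta+\ell^2\eta\le2\ell B\eta=\delta/4$. $\square$

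**Lemma 5.** *The initial matching has law $\nu$ and is generated in expected time $O(n\log^2 n)$. It satisfies $h\le15n/16$ with probability at least $1/16$.*

**Proof.** The expected number of copies alive at time $0$ is at most $n/4$. A given copy has at most $1/2$ parents in expectation, and their ages at its birth are exponential with mean one.

Consider chains that start from a copy alive at time $0$ and pass $r$ times to a parent. Give a chain the weight $e^{T/4}$, where $-T$ is the birth time of its last member. An exponential variable $Y$ of mean one has $\mathbb Ee^{Y/4}=4/3$. By the Mecke formula for Poisson processes, the expected total weight of these chains is therefore at most $(n/4)(4/3)(2/3)^r$. These bounds sum to $n$. So the ancestry is almost surely finite, and it reaches beyond time $-T$ with probability at most $ne^{-T/4}$.

The kept copies therefore form a stationary Markov chain on matchings. It adds $\{x,y\}$ at rate $A(x,y)/4$ when both endpoints are free, and deletes each edge at rate one. By detailed balance, its unique stationary law is $\nu$.

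Processing $[-T,0]$ amounts to sorting the copies and following parent links. Its cost has root mean square $O(nT\log(nT))$. The tail bound above and the Cauchy–Schwarz inequality give total expected time $O(n\log^2n)$.

Finally,

$$
\nu(x\text{ covered})=\sum_y\tfrac14A(x,y)\,\nu(x,y\text{ both uncovered})\le\tfrac14 .
$$

Hence any two vertices are both uncovered with probability at least $1/2$. The same identity then gives $\nu(x\text{ covered})\ge1/8$. The covered fraction of $R$ has mean at least $1/8$, so it is at least $1/16$ with probability at least $1/16$. $\square$

**Proof for Theorem 1.**

*Exactness.* Let the *record* of an attempt consist of the initial value of $h$, the edges parked in step 2, and the outcomes of the pushes together with their values of $z$ or $E$. We claim that, given any record without an abort, $M$ has law $\mu_{h,U}$.

After step 1, the ordinary edges have weight proportional to $\prod A(x,y)$ among matchings of their size, and the hubs are assigned uniformly. This is $\mu_{h,\emptyset}$. Parking the edge of a specified hub preserves the claim by conditioning, and a push preserves it by Theorem 2(a).

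In step 4, suppose $U$ consists of $k$ hubs on each side. All matchings of positive weight then have the same number of edges between ordinary vertices. Changing the factor $1-h/n$ does not affect the law, so $\mu_{h,U}=\mu_{h-k,\emptyset}$. At termination $M$ has law $\mu_{0,\emptyset}=\mu$, whatever the record. Restarting after an abort does not change this.

*Length of a round.* For a push, let $X=1$ if its step 2 leads to step 5, let $X=m$ if its step 3 is reached, and let $X=0$ otherwise. A failed push has $X\ge1$ and parks at most $4\ell X$ vertices. By Theorem 2(b), $\mathbb P(X\ge j)\le(2\delta)^j$ given the entire past.

We may therefore dominate the values of $X$ in a round by independent variables $X_1,X_2,\dots$ with $\mathbb P(X_i\ge j)=(2\delta)^j$. Put

$$
S_T=X_1+\dots+X_T,\qquad T^*=\min\{T\ge1:T>5\ell S_T\},\qquad S^*=S_{T^*}.
$$

A round starts with one ordinary parked vertex, and every success removes one. If push $T+1$ takes place, the first $T$ pushes therefore include at most $4\ell S_T$ successes and at most $S_T$ failures, so $T\le5\ell S_T$. It follows that the round has at most $T^*$ pushes, and that

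$$
T^*\le1+5\ell S^*,\qquad |U|\le2+4\ell S^*\ \text{ throughout the round.}\tag{4}
$$

Suppose $S^*\ge j\ge1$. The first $T$ with $S_T\ge j$ satisfies $T-1\le5\ell(j-1)$, and so $S_{5\ell j}\ge j$. With $\theta=1/(20\ell\delta)\ge1$ we have

$$
\mathbb E\,\theta^{X_1}\le(1-2\delta\theta)^{-1}\le e^{1/(5\ell)} .
$$

Markov's inequality gives

$$
\mathbb P(S^*\ge j)\le(20e\ell\delta)^j\le e^{-j}.\tag{5}
$$

In particular $T^*$ is integrable. Wald's identity and (4) give $\mathbb ES^*\le4\delta(1+5\ell\,\mathbb ES^*)$, whence

$$
\mathbb ES^*\le5\delta,\qquad \mathbb ET^*\le1+25\ell\delta\le2 .\tag{6}
$$

*Aborts.* Every round decreases $h$, so each value of $h$ occurs at most once and there are at most $n$ rounds. After step 1, an attempt can abort in three ways.

- The bound $|U|\le B$ is violated. By (4) this requires $S^*\ge2\log n$. By (5) its probability over all rounds is at most $1/n$.
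- No hub is available. This cannot happen at the first push of a round. At a later push it requires $S^*\ge1$ and $h\le|U|\le6\ell S^*$. Its total probability is at most $\sum_{h\ge1}\mathbb P(6\ell S^*\ge h)\le30\ell\delta\le0.03$.
- A push aborts in its step 1 or step 5. This has probability $O(\kappa)$ per push, hence $O(n\kappa)$ in total by (6).

These sum to less than $1/2$. By Lemma 5, an attempt is completed with probability at least $1/32$. It remains to bound the expected cost of one attempt.

*Cost.* The walks in step 1 of a push cost $O(\ell/Q)=O(\ell n/|D|)$ in expectation. The rare computations of $Q$ and $G$ cost $O(\kappa\ell n^2)=O(1)$ in expectation.

The expected number of tests is at most $2\delta$, and a test other than an audit costs $O(B)$. With adjacency arrays it also needs one scan of the array of $y_i$, costing $O(d)$. Since $\delta d=8\ell B$, a push has conditional expected cost

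$$
O(\ell n/|D|+\ell B)
$$

in either input model. By (6), the second term contributes $O(\ell Bn)$ in total.

We have $|D|\ge h/2$ for the first push of every round, and for all pushes in rounds with $h\ge2B$. For these pushes the first term contributes $O(\sum_h\ell n/h)=O(\ell n\log n)$. The remaining pushes are the later ones in rounds with $h<2B$. Their expected number is at most $2B\cdot25\ell\delta\le B$, and each costs $O(\ell n)$.

Adding the cost of the initial matching, the total is $O(\ell Bn)=O(\gamma^{-2}n\log^3n)$. $\square$

**Proof for Corollary 3.** We may assume that $n$ is large in terms of $\rho$. For entries in $[1,\rho]$, alternately normalizing rows and columns makes all line sums $1+O_\rho(\vartheta^k)$ after $k$ sweeps, where $\vartheta<1$ depends only on $\rho$ [20]. After $O_\rho(\log n)$ sweeps and multiplication by a scalar, we obtain $\tilde K(i,j)=a_iK(i,j)b_j$ with all line sums in $[1-n^{-3},1]$.

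Write $a=\sum a_i$ and $b=\sum b_j$. The line sums give

$$
\frac1{2\rho b}\le a_i\le\frac1b,\qquad \frac1{2\rho a}\le b_j\le\frac1a,\qquad \frac n{2\rho}\le ab\le n .
$$

So every entry of $\tilde K$ lies between $1/(4\rho^2n)$ and $2\rho^2/n$.

Let $r_i$ and $c_j$ be the amounts by which the row and column sums fall short of one. Put

$$
A_0(i,j)=\tilde K(i,j)+\frac{r_ic_j}{\sum_kr_k},
$$

omitting the last term if all deficits vanish. Then $A_0$ is doubly stochastic and exceeds $\tilde K$ by at most $n^{-3}$ in each entry. With $\gamma=1/(4\rho^2)$, the matrix $A_0-\gamma J/n$ is $1-\gamma$ times a doubly stochastic matrix. Hence $\|A_0-J/n\|\le1-\gamma$, and Theorem 1 applies with $\eta=3\rho^2/n$. Alias tables for drawing from its rows and columns in constant time can be built in time $O(n^2)$ [21].

Draw $\sigma$ by Theorem 1 and accept it with probability $\prod_i\tilde K(i,\sigma(i))/A_0(i,\sigma(i))$, repeating if necessary. This probability is at least $(1-4\rho^2n^{-2})^n\ge1/2$. The accepted permutation has law proportional to $\prod_i\tilde K(i,\sigma(i))$, and hence to $\prod_iK(i,\sigma(i))$. $\square$
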